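\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sD}{\mathcal D}
\newcommand{\sT}{\mathcal T}
\newcommand{\sU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\wM}{\widetilde M}
\newcommand{\hX}{\widehat X}
\newcommand{\hth}{\widehat\theta}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ric}{Ric}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
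\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1. #2}\ }

\title[Killing fields and the decomposition theorem]
{Killing fields and the decomposition theorem\\
for singular K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a direct proof of the Beauville--Bogomolov decomposition for
numerically $K$-trivial compact K\"ahler varieties with log terminal
singularities, a theorem of Bakker, Guenancia and Lehn. The proof uses
neither the projective case nor deformation theory. Its main point is that
the non-flat factors of the singular Ricci-flat metric have no local
holomorphic Killing fields, which forces the holonomy foliations to have
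closed leaves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Up to a finite \'etale cover, a compact K\"ahler manifold with $c_1=0$ is a
product of a torus, irreducible Calabi--Yau manifolds and irreducible
symplectic manifolds \cite{Bog74,Bea83}. For projective varieties with log
terminal singularities, the corresponding statement was established by
H\"oring--Peternell \cite{HP19}, building on \cite{GKP16,Dru18,GGK19}.
Bakker--Guenancia--Lehn \cite[Theorem~A]{BGL22} then removed the
projectivity assumption. The purpose of this note is to give a direct proof
of their theorem.

\begin{bigthm}\label{thm:A}
Let $X$ be a normal compact K\"ahler variety with log terminal singularities
and $c_1(K_X)=0$ in $H^2(X,\Q)$. Then $X$ has a quasi-\'etale cover of the
form
\[
T\times\prod_iY_i\times\prod_jZ_j,
\]
with $T$ a complex torus, each $Y_i$ irreducible Calabi--Yau, and each $Z_j$
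irreducible holomorphic symplectic.
\end{bigthm}

By a \emph{quasi-\'etale cover} we mean a finite surjective morphism of
normal varieties that is \'etale in codimension one. The building blocks are
those of Greb--Kebekus--Peternell \cite{GKP16}, in the formulation of
\cite{BGL22}.

\begin{definition}
A compact K\"ahler variety with rational singularities is \emph{irreducible
Calabi--Yau} (ICY) if, on each of its quasi-\'etale covers, a nowhere
vanishing form of top degree generates the algebra of global reflexive
forms. It is \emph{irreducible holomorphic symplectic} (IHS) if, on each such
cover, a symplectic form generates this algebra.
\end{definition}

The existing proof, surveyed in \cite{Gue25}, has two stages. The projective
case rests on algebraic integrability criteria for foliations, positivity of
reflexive sheaves and the minimal model program; see \cite{Cam20} for a
shortened version. The K\"ahler case is reduced to it by constructing a
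locally trivial algebraic approximation and passing product structures to the
limit.

We bypass both stages and work with a single Ricci-flat metric on $X^\reg$,
much as in the smooth case. This metric is in general incomplete, so the
global splitting theorems of de Rham and Cheeger--Gromoll do not apply. Our
substitute for the latter is the following.

\begin{bigthm}\label{thm:B}
Let $X$ be a compact K\"ahler variety with canonical singularities and
trivial canonical sheaf, and let $\omega$ be the singular Ricci-flat metric in
a K\"ahler class. Every holomorphic Killing field on an open subset of
$(X^\reg,\omega)$ is tangent to the flat factor of the local de Rham
decomposition.
\end{bigthm}

Theorem~\ref{thm:A} follows along these lines. If a leaf of a parallel
foliation accumulated somewhere, the transverse metric would have local
isometries arbitrarily close to the identity, hence a Killing field. So the
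leaves are closed whenever the foliation contains the flat factor. Almost all
of them have finite volume by Fubini's theorem, and therefore analytic
closure. The flat factor is dealt with by Bieberbach's theorem. Finally, once
two complementary parallel foliations have analytic leaves, the graph of a
local product chart closes up to a correspondence between $X$ and a product,
and this correspondence is quasi-\'etale on both sides.

The only results about singular $K$-trivial varieties that we take from the
literature are the existence of the metric \cite{EGZ09,Pau08} and the fact
that $K_X$ is torsion \cite{CGP23}. Both are also inputs to \cite{BGL22}. The
other tools are classical and are stated in Section~\ref{sec:background}.

Several ideas have antecedents. The study of the holonomy of $X^\reg$ comes
from \cite{GGK19,CGGN22}, and so does the Bochner principle, which we reprove.
Our Liouville theorem (Proposition~\ref{prop:liouville}) is a relative of the
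flatness criteria for pseudoeffective sheaves in \cite{HP19,CCP19,CDM26}.
That Killing fields govern the leaf closures of a Riemannian foliation is the
theme of Molino's theory \cite{Mol88}. Analysing vector fields on a universal
cover through an abelian ideal is in the spirit of Nadel \cite{Nad90}, and
local Killing fields are combined with the Bochner principle in the study of
holomorphic geometric structures, see \cite{BDG19}.
Proposition~\ref{prop:split} is a metric counterpart of Druel's splitting
theorem \cite{Dru18}. Its second step, which uses bounded potentials and
compares K\"ahler forms to prove finiteness, adapts ideas from
\cite[\S7]{BGL22}. For projective $X$, a different Riemannian approach to the
torus factor, based on RCD spaces, is given in \cite{FGSW26}.

\subsection*{Outline}
\begin{itemize}
\item Section~\ref{sec:background}. We fix the setting and list the results
we quote.
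\item Section~\ref{sec:liouville}. We show that plurisubharmonic Finsler
metrics on tensor bundles are parallel.
\item Section~\ref{sec:killing}. We prove Theorem~\ref{thm:B}.
\item Section~\ref{sec:leaves}. We deduce that leaves are analytic and treat
the flat factor.
\item Section~\ref{sec:split}. We pass from analytic leaves to a product.
\item Section~\ref{sec:proof}. We prove Theorem~\ref{thm:A} by induction on
the dimension.
\end{itemize}

\subsection*{Notation and conventions}
Varieties are reduced and irreducible complex spaces. We write
$dd^c=i\partial\bar\partial$ and $\Delta=\tr_\omega dd^c$, and abbreviate
plurisubharmonic to psh. A \emph{holomorphic Killing field} is a real vector
field preserving both the metric and the complex structure $J$. For a
holomorphic vector field $w$, we let $\exp(w)$ be the time-one flow of
$w+\bar w$, where it is defined. The letter $C$ denotes a positive constant
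that may change from line to line.

\section{Background on the Ricci-flat metric}\label{sec:background}

\subsection{Classical results}\label{sec:classical}
We use the following theorems by name.
\begin{itemize}
\item \emph{Grauert--Remmert} \cite[Satz~4]{GR56}. On a normal complex space,
psh functions extend across analytic subsets of codimension at least two.
\item \emph{Ivashkovich} \cite{Iva92}. A meromorphic map from a domain in
$\C^N$ to a compact K\"ahler manifold extends meromorphically to the envelope
of holomorphy.
\item \emph{Bishop} \cite{Bis64}. Let $E$ be an analytic subset of a compact
hermitian manifold. A pure-dimensional analytic subset of the complement of
$E$ with finite volume has analytic closure.
\item \emph{Fujiki} \cite{Fuj78}. The cycle space of a compact K\"ahler
manifold has countably many irreducible components, all compact.
\item \emph{Nomizu} \cite{Nom60}. On a simply connected real-analytic
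Riemannian manifold, complete or not, every germ of Killing field extends
globally.
\item \emph{J\"orgens--Calabi--Pogorelov} \cite{Pog72}. A smooth convex
function on $\R^a$ whose Hessian determinant is a positive constant is a
quadratic polynomial.
\item \emph{Bieberbach} \cite[\S7.5]{Rat06}. A discrete group of Euclidean
isometries of finite covolume contains a full lattice of translations.
\end{itemize}
Recall also that a finite \'etale cover of a dense Zariski open subset of a
normal variety extends uniquely to a finite normal cover
\cite[Theorem~3.4]{DG94}, and that quasi-\'etale covers are \'etale over the
regular locus by purity. A variety that is finite over a compact K\"ahler
space is K\"ahler, and K\"ahler classes pull back to K\"ahler classes
\cite[Proposition~3.6]{GK20}.

\subsection{The metric}
Let $X$ be a compact K\"ahler variety of dimension $n\geq1$ with canonical
singularities, whose canonical sheaf is trivialized by a form $\Omega$. Fix a
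K\"ahler form $\theta$ on $X$ and put $M=X^\reg$. Let $\pi:\hX\to X$ be a
projective resolution that is an isomorphism over $M$ and such that
$\hX\setminus M$ is a divisor, with components $E_i=\{s_i=0\}$. For suitable
$c_i>0$ and hermitian metrics, the function $\psi_0=\sum c_i\log|s_i|^2$ is
such that $\theta+dd^c\psi_0$ extends from $M$ to a K\"ahler form $\hth$ on
$\hX$.

\begin{theorem}[\cite{EGZ09,Pau08}]\label{thm:EGZ}
There is a bounded $\theta$-psh function $\varphi$, unique up to a constant,
such that the top power of $\omega=\theta+dd^c\varphi$ is a constant multiple
of $\Omega\wedge\overline\Omega$. On $M$, the current $\omega$ is a Ricci-flat
K\"ahler metric. If $\varphi$ is normalized so that
$\psi:=\psi_0-\varphi\leq-1$, then
\begin{equation}\label{eq:tsuji}
e^{C\psi}\,\hth\leq\omega\leq e^{-C\psi}\,\hth\qquad\text{on }M.
\end{equation}
\end{theorem}

Inequality \eqref{eq:tsuji} is the estimate, going back to Tsuji
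\cite{Tsu88}, by which smoothness on $M$ is proved. Since it is seldom part
of the statement, we recall its derivation. Write $\omega^n=\varrho\,\hth^n$,
where $\varrho$ is a constant multiple of $|\pi^*\Omega|^2_{\hth}$. Let
$\omega_\eps=\pi^*\theta+\eps\hth+dd^c\varphi_\eps$ be Yau's solution of
$\omega_\eps^n=c_\eps(\varrho+\eps)\hth^n$. Suitably normalized, the
$\varphi_\eps$ are uniformly bounded and tend to $\varphi$
\cite{EGZ09,DP10}. As $\Ric\omega_\eps\leq C\hth$, the Aubin--Yau inequality
gives, for a constant $b$ independent of $\eps$,
\[
\Delta_{\omega_\eps}\bigl(\log\tr_{\hth}\omega_\eps
+b(\psi_0-\varphi_\eps)\bigr)\geq\tr_{\omega_\eps}\hth-bn .
\]
The function in parentheses attains its maximum in $M$. At that point
$\tr_{\omega_\eps}\hth\leq bn$, so $\tr_{\hth}\omega_\eps\leq C$ there because
$\varrho$ is bounded. This gives the upper bound in \eqref{eq:tsuji}. The
lower bound follows since $\varrho\geq e^{C\psi}$.

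The metric $\omega$ is real-analytic on $M$ by elliptic regularity. By
uniqueness, its pullback to a quasi-\'etale cover is the metric of
Theorem~\ref{thm:EGZ} for that cover. Since $\varphi$ is bounded,
Bedford--Taylor theory \cite{BT82} gives
\begin{equation}\label{eq:BT}
\int_M\hth^{\,j}\wedge\omega^{n-j}=[\hth]^j\cdot[\pi^*\theta]^{n-j}<\infty
\qquad(0\leq j\leq n).
\end{equation}

\begin{lemma}\label{lem:H1}
Every class in $H^1(M,\R)$ is represented by the real part of a holomorphic
$1$-form on $\hX$, and every closed holomorphic $1$-form on $M$ extends to
$\hX$.
\end{lemma}

\begin{proof}
Pluriharmonic functions on $M$ are constant, by Grauert--Remmert and the
maximum principle. By the $dd^c$-lemma, the classes $[E_i]$ are therefore
linearly independent. The exact sequence
$H^1(\hX,\R)\to H^1(M,\R)\to\bigoplus\R E_i\to H^2(\hX,\R)$ and Hodge theory
give the first claim. For a closed holomorphic $1$-form $\alpha$ on $M$, write
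$\operatorname{Re}\alpha=\operatorname{Re}\alpha'+dh$ with $\alpha'$
holomorphic on $\hX$. Then $h$ is pluriharmonic, so $\alpha=\alpha'$.
\end{proof}

\subsection{Holonomy}
Let $\varpi:\wM\to M$ be the universal cover and $\Gamma$ its deck group. The
local de Rham theorem \cite[Theorem~IV.5.4]{KN63} and the Berger--Simons
classification \cite[Chapter~10]{Bes87} do not require completeness. They give
an orthogonal splitting into parallel holomorphic subbundles
\begin{equation}\label{eq:holonomy}
T_{\wM}=F\oplus A_1\oplus\dots\oplus A_\ell ,
\end{equation}
unique up to the order of the $A_i$, such that the holonomy group of $\wM$ is
$H_1\times\dots\times H_\ell$. Here $F$ is flat, $A_i$ has rank $a_i\geq2$,
and $H_i$ acts only on $A_i$, as $\SU(a_i)$ or $\Sp(a_i/2)$. In both cases
$H_i$ is transitive on the unit sphere. The group $\Gamma$ permutes the $A_i$,
so a quasi-\'etale cover puts us in the following situation.

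\begin{setting}\label{setting}
The variety $X$ and the metric $\omega$ are as above, and $\Gamma$ preserves
each summand of \eqref{eq:holonomy}. We use the same letters for the induced
subbundles of $T_M$.
\end{setting}

We work in Setting~\ref{setting} until the end of Section~\ref{sec:split}. If
$T_M=A\oplus B$ is an orthogonal splitting into parallel subbundles, each
point has a neighborhood that is a K\"ahler product $S\times S'$ of two balls,
with $A=T_S$ and $B=T_{S'}$. We call it a \emph{box}, and we call its slices
\emph{plaques}. Holomorphic isometries between germs will often be extended
by the following remark. Such a germ is linear in normal coordinates. By
analyticity it therefore extends to every ball on which normal coordinates are
defined at both its source and its target.

\section{A Liouville theorem for tensor bundles}\label{sec:liouville}

A \emph{tensor bundle} is a parallel subbundle $\sT$ of a finite direct sum of
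bundles $T_M^{\otimes p}\otimes(T_M^*)^{\otimes q}$. A function $u$ on its
total space is \emph{log-homogeneous} if $u(\lambda v)=u(v)+\log|\lambda|$ for
$\lambda\in\C$.

\begin{proposition}\label{prop:liouville}
A log-homogeneous psh function $u\not\equiv-\infty$ on a tensor bundle $\sT$
is invariant under parallel transport. If $\sT=A_i$, there is no such
function.
\end{proposition}

\begin{proof}
Consider the function $f=u-\log|v|_\omega$ on the bundle $\mathbb P(\sT)$ of
lines in $\sT$.

\step{1}{We have $f\leq C|\psi|$.}
For this step we may compose $u$ with an orthogonal projection, which is
holomorphic, and assume that $\sT$ is a sum of full tensor bundles. It then
extends to $X$ as a sum of tensor products of $T_X$ and $\Omega_X^1$. Let
$t_1,\dots,t_N$ generate this coherent sheaf on an open set $U\subset X$. The
function $(x,c)\mapsto u(\sum c_jt_j(x))$ is psh on $U^\reg\times\C^N$, so it
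is locally bounded above on $U\times\C^N$ by Grauert--Remmert. After shrinking
$U$ we get $u(\sum c_jt_j)\leq C+\log|c|$. The $t_j$ are meromorphic tensors on
$\pi^{-1}(U)$ that generate away from $\bigcup E_i$. By Cramer's rule, the
Nullstellensatz and \eqref{eq:tsuji}, each $v\in\sT_x$ can be written as
$\sum c_jt_j(x)$ with $|c|\leq e^{-C\psi(x)}|v|_\omega$. Finitely many such $U$
cover $X$.

\step{2}{There are smooth functions $\chi_k:M\to[0,1]$, supported in the
compact sets $\{\psi\geq-2k-1\}$, with $\chi_k\to1$ and
$k\|\Delta\chi_k\|_{L^1(\omega^n)}\to0$.}
We have $dd^c\psi=\hth-\omega$ on $M$. The class $[\hth]-[\pi^*\theta]$ is a
combination of the $[E_i]$, and $[E_i]\cdot[\pi^*\theta]^{n-1}=0$ because
$\dim\pi(E_i)\leq n-2$. So \eqref{eq:BT} shows that $\Delta\psi$ is integrable
with integral zero. Let $m$ be a smooth convex function with $m(t)=0$ for
$t\leq-1$ and $m(t)=t$ for $t\geq1$, and put $\psi_k=m(\psi+k)-k$. Then
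\[
\Delta\psi_k=m'(\psi+k)\,\Delta\psi+m''(\psi+k)\,|\partial\psi|^2 .
\]
The left side has integral zero, as $\psi_k+k$ has compact support. The first
term on the right tends to $\Delta\psi$ in $L^1$. Hence the second term, being
nonnegative, tends to $0$ in $L^1$. Thus $\Delta\psi_k\to\Delta\psi$ in $L^1$,
and $\chi_k=1+(\psi_{2k}-\psi_k)/k$ has the required properties.

\step{3}{Integration by parts.}
Let $r$ be the rank of $\sT$ and $\eta=dd^c\log|v|_\omega$, a smooth closed
form on $\mathbb P(\sT)$. The Chern connection splits it as $\eta_V+\eta_H$,
where $\eta_V$ is the Fubini--Study form of the fibers and the horizontal form
$\eta_H$ is given by the curvature of $\sT$. Ricci-flatness gives
$\eta_H\wedge\omega^{n-1}=0$. Therefore the closed form
\[
\Theta:=\omega^{n-1}\wedge\eta^{r-1}=\omega^{n-1}\wedge\eta_V^{r-1}
\]
is positive and satisfies $\eta\wedge\Theta=0$. In particular
$dd^cf\wedge\Theta=(\eta+dd^cf)\wedge\Theta\geq0$. With
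$\beta(t)=\log(1+e^t)$ we obtain
\[
dd^c\beta(f)\wedge\Theta\geq\beta''(f)\,
i\partial f\wedge\bar\partial f\wedge\Theta .
\]
This is clear for smooth $f$. In general, regularize locally, keeping
$\eta+dd^cf\geq0$, and use Fatou's lemma; recall that
$f\in W^{1,1}_{\rm loc}$. By Step~1 we have $0\leq\beta(f)\leq Ck$ over the
support of $\chi_k$, so
\[
\int\chi_k\,\beta''(f)\,i\partial f\wedge\bar\partial f\wedge\Theta
\leq\int\beta(f)\,dd^c\chi_k\wedge\Theta
\leq Ck\,\|\Delta\chi_k\|_{L^1}\longrightarrow0 .
\]
Hence the horizontal derivatives of $f$ vanish almost everywhere. The flow of
the horizontal lift of a vector field on $M$ thus preserves $f$ almost
everywhere. It then preserves $f$ everywhere, since a psh function equals its
essential upper limit at each point. This proves the first claim.

If $\sT=A_i$, transitivity of $H_i$ makes $f$ constant, so $\eta\geq0$. Then
$\eta_H$ is semipositive and traceless, hence zero. This says that $A_i$ is
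flat, which is absurd.
\end{proof}

\begin{corollary}[Bochner principle, cf.\ \cite{GGK19,CGGN22}]
\label{cor:bochner}\
\begin{enumerate}
\item Every holomorphic tensor on $M$ is parallel.
\item Let $\tau\neq0$ be a holomorphic tensor on $\wM$ with
$\gamma^*\tau=\kappa(\gamma)\tau$ for a character $\kappa:\Gamma\to\C^*$. Then
$\tau$ vanishes nowhere, it spans a parallel line bundle, and $|\tau|$ is
constant along the leaves of each $A_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (2), Lemma~\ref{lem:H1} provides a holomorphic function $h$ on $\wM$ such
that $dh$ descends to $M$ and
$\operatorname{Re}(\gamma^*h-h)=\log|\kappa(\gamma)|$. In (1), lift the tensor
to $\wM$ and take $h=0$. Put $\tau'=e^{-h}\tau$. The function
$v\mapsto\log|\langle\tau',v\rangle|$ descends to the dual tensor bundle on
$M$, so it is invariant under parallel transport. This means that
$\nabla\tau'=i\alpha\otimes\tau'$ for a real $1$-form $\alpha$. Since $\tau'$
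is holomorphic, $\alpha^{0,1}=0$, and so $\tau'$ is parallel. Finally $dh$ is
parallel by (1), so it vanishes on each $A_i$.
\end{proof}

\section{Local Killing fields}\label{sec:killing}

\subsection{Commuting frames}
Let $D$ be one of the summands in \eqref{eq:holonomy}. Suppose that $W$ is a
$\Gamma$-stable vector space of commuting holomorphic vector fields on $\wM$
such that evaluation is an isomorphism $W\to D_x$ for every $x$. When $D=F$ we
always take for $W$ the hermitian space of parallel fields. The map
\[
e(x,w)=\varpi(\exp(w)x)
\]
is holomorphic near $\wM\times\{0\}$ and satisfies
$e(\gamma x,\gamma_*w)=e(x,w)$ for $\gamma\in\Gamma$.

Given a meromorphic extension of $e$ to a domain, with values in $\hX$, let
$\sU$ be the set where it is holomorphic with values in $M$. This is the
complement of a proper analytic subset, so it is connected, and analytic
identities valid near $\wM\times\{0\}$ persist on it. In particular, the
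derivative of $e$ in the direction $(0,w')$ equals its derivative in the
direction $(w'(x),0)$. Hence
\begin{equation}\label{eq:flow}
e(x,w+w')=e(\exp(w')x,w)\qquad\text{for }(x,w)\in\sU\text{ and small }w'.
\end{equation}
Likewise, if $D=F$, each $e(\cdot,w)$ is a local isometry on its slice of
$\sU$.

\begin{lemma}\label{lem:entire}
The map $e$ extends to a meromorphic map $\wM\times W\dashrightarrow\hX$.
\end{lemma}

\begin{proof}
The quotient $(\wM\times W)/\Gamma$ is the total space of $D$ over $M$. Call an
open neighborhood of the zero section \emph{balanced} if it is stable under
scalars of modulus at most $1$. Two such sets have connected intersection, so
there is a largest one, $\sD$, to which $e$ extends meromorphically. Write
$\sD=\{u<0\}$ with $u$ log-homogeneous.

Over a small ball $U\subset M$, the envelope of holomorphy of
$\sD|_U\subset U\times W$ is again a balanced domain in $U\times W$. This is
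seen by expanding holomorphic functions into fiberwise homogeneous
polynomials, cf.\ \cite[\S3.1]{JP00}. By Ivashkovich's theorem and maximality,
$\sD|_U$ is pseudoconvex. Thus $u$ is psh or identically $-\infty$. If
$D=A_i$, Proposition~\ref{prop:liouville} gives $u\equiv-\infty$, as desired.

If $D=F$, the same proposition shows that $\sD$ lifts to $\wM\times N$ for a
neighborhood $N$ of $0$ in $W$. It suffices to show that $B(0,r)\subset N$
implies $B(0,3r/2)\subset N$. Fix $x\in\wM$. For $w\in B(0,r)$ outside a proper
analytic subset, we have $(x,w)\in\sU$, and $e(\cdot,w)$ lifts to a germ of
holomorphic isometry $g:(\wM,x)\to\wM$. This germ acts unitarily on $W$, and
\eqref{eq:flow} gives
\[
e(y,w+w')=e(g(y),g_*w')
\]
for $y$ near $x$ and small $w'$. The right side is meromorphic for $|w'|<r$.
So, for $y$ near $x$, the map $e$ extends to the ball $B(w,r)$. These
extensions agree, because the balls are convex and all contain $0$. Finitely
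many of the balls cover $B(0,3r/2)$, and we conclude by maximality of $\sD$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
The statement can be checked on a quasi-\'etale cover, so we may assume
Setting~\ref{setting}. By Nomizu's theorem, a germ of holomorphic Killing field
extends to a field $V$ on $\wM$, which is holomorphic by analyticity. Its local
flow preserves each summand of \eqref{eq:holonomy}, hence so does $\nabla V$.
The components of $V$ are therefore holomorphic Killing fields too.

Fix $A=A_i$, of rank $a$, and let $\fg$ be the finite-dimensional Lie algebra
of holomorphic Killing fields on $\wM$ that are tangent to $A$. We assume
$\fg\neq0$ and seek a contradiction. For $V\in\fg$, the endomorphism
$\nabla V$ is skew with image in $A$, so it vanishes on $A^\perp$. Thus, in a
box $S\times S'$ for $A\oplus A^\perp$, the field $V$ is a vector field on $S$.

Put $\fa=\fg$ if $\fg$ is semisimple. Otherwise let $\fa$ be the last nonzero
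term of the derived series of the radical, which is abelian. In both cases
$\fa$ is $\Gamma$-stable. So is the complex span $W$ of the fields $V^{1,0}$
with $V\in\fa$, a nonzero quotient Lie algebra of $\fa\otimes\C$.

\step{1}{The algebra $\fa$ is not semisimple.}
Otherwise $W$ is semisimple. Choose bases $(w_j)$ and $(w^j)$ of $W$ that are
dual for the Killing form, and set
\[
K(x,y)=\sum_jw_j(x)\otimes w^j(y)\in A_x\otimes A_y .
\]
This is a nonzero $\Gamma$-invariant holomorphic section over
$\wM\times\wM$. Let $d$ be its order of vanishing along the diagonal. Its
leading term $K_d$ is a nonzero holomorphic section of
$\Sym^dA^*\otimes A\otimes A$ on $M$, so it is parallel by
Corollary~\ref{cor:bochner}. At a point $x$ it is a homogeneous polynomial map
$A_x\to A_x\otimes A_x$ that is equivariant for $H_i$, hence for
$\mathrm{SL}(A_x)$ or the complex symplectic group. By the first fundamental
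theorem of invariant theory \cite{Wey39}, either $d=0$ and $K_d$ is a
symplectic bivector, or $d=2$ and $K_d(v)=c\,v\otimes v$ with $c\neq0$.

The first case is impossible because $K(x,x)$ is symmetric. In the second,
contract $K(x,\cdot)$ with a nonzero $\xi\in A_x^*$. This gives an element of
$W$ whose leading term at $x$ is the field $v\mapsto c\,\xi(v)v$, of divergence
$c(a+1)\xi(v)\neq0$. But $W$ acts on the line of parallel holomorphic volume
forms of $A$, and the action is trivial since $W=[W,W]$. So the elements of $W$
are divergence-free, and so are their leading terms. This is a contradiction.
From now on $\fa$ is abelian.

\step{2}{Evaluation $W\to A_x$ is an isomorphism for every $x$.}
We use a Wronskian. Let $w_1,\dots,w_N$ be a basis of $W$. For $m$ large, the
wedge product of their $m$-jets is a nonzero holomorphic section of
$\bigwedge^NJ^m(A)$. The order of vanishing of jets induces a filtration of
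this bundle. Take the smallest step containing our section, and let $\tau$ be
the image of the section in the corresponding graded piece. Then $\tau$ is a
nonzero holomorphic tensor on $\wM$, and $\Gamma$ rescales it by the
determinant of its action on $W$. At a general point $x$ it spans
$\bigwedge^NG_x$, where
\[
G_x\subset\bigoplus_{j\leq m}\Sym^jT^*_x\otimes A_x
\]
is the graded space spanned by the leading terms at $x$ of the elements of
$W$. By Corollary~\ref{cor:bochner}, $G_x$ is holonomy invariant. Its part of
degree zero is the image of $W\to A_x$, which is nonzero and hence all of
$A_x$.

Thus $W$ contains a commuting frame of $T_S$ near $x$, and every element of $W$
has constant coefficients in this frame. It follows that $N=a$ and
$\tau=w_1\wedge\dots\wedge w_a$. By Corollary~\ref{cor:bochner} again, $\tau$
vanishes nowhere and $|\tau|$ is constant along the leaves of $A$.

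\step{3}{The metric on a leaf comes from a convex function on $\R^a$.}
If $V$ and $JV$ both lie in $\fa$, then $\nabla V$ is both skew and symmetric.
Then $V$ is a parallel section of $A$, so $V=0$. Hence $\fa$ is a real form of
$W$, and a basis $V_1,\dots,V_a$ of $\fa$ identifies $W$ with $\C^a$.

Fix $x\in\wM$. By Lemma~\ref{lem:entire}, the form
\[
e(x,\cdot)^*\omega=i\sum g_{jk}\,dz_j\wedge d\bar z_k
\]
is real-analytic and semipositive outside a proper analytic subset
$\Sigma\subset\C^a$. Near $0$ it is the metric of the plaque through $x$. As the
$V_j$ are Killing fields, $g(z+t)=g(z)$ for small $z\in\C^a$ and small
$t\in\R^a$. This identity persists on the connected set of all $(z,t)$ with
$z,z+t\notin\Sigma$. No translate of $\R^a$ lies in $\Sigma$, so $g$ is a
real-analytic function of $y=\operatorname{Im}z$, defined on all of $\R^a$.

Write $g=P+iQ$, with $P$ real symmetric and $Q$ real skew. Since the form is
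closed, $\partial g_{jk}/\partial y_l$ is symmetric in $j$ and $l$. Hence $Q$
is constant and $P$ is the Hessian of a convex function on $\R^a$.

\step{4}{Conclusion.}
The functions $\omega(V_j,V_k)$ are constant on $\wM$, because the $V_j$
commute and preserve $\omega$. Their values are $-2Q_{jk}$. So $Q$ is a
$\Gamma$-invariant form on $\fa$. By Step~2, its complex bilinear extension
defines a holomorphic section $\sigma$ of $\bigwedge^2A^*$ on $M$, which is
parallel.

For $y$ near $0$, choose a real basis in which $P(y)$ is the identity and $Q$
is block diagonal, with nonzero blocks
$\left(\begin{smallmatrix}0&\nu_j\\-\nu_j&0\end{smallmatrix}\right)$, where
$0<\nu_j<1$. The nonzero singular values of $\sigma$ with respect to $g$ are
the numbers $\nu_j(1-\nu_j^2)^{-1/2}$. Since $\sigma$ is parallel, the $\nu_j$
do not depend on $y$. Now
\[
\det g=\det P\cdot\prod_j(1-\nu_j^2),
\]
and $\det g$ is a constant multiple of $|\tau|^2$, hence constant. So $\det P$
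is a positive constant near $0$, and on all of $\R^a$ by analyticity. By the
J\"orgens--Calabi--Pogorelov theorem, $g$ is constant. As $x$ was arbitrary,
$A$ is flat. This contradiction proves Theorem~\ref{thm:B}. \qed

\section{Leaves of parallel foliations}\label{sec:leaves}

We call a leaf of a parallel subbundle of $T_M$ \emph{analytic} if it is the
intersection of $M$ with a closed subvariety of $X$.

\subsection{Foliations containing the flat factor}
Let $T_M=A\oplus B$, where $A$ is the sum of some of the $A_i$ and
$B=A^\perp$. Let $a$ and $b$ be the ranks.

\begin{lemma}\label{lem:discrete}
Let $S\times S'$ be a box, $s\in S$, and $K\subset S$ compact. Only finitely
many germs of holomorphic isometries $(S,s)\to S$ send $s$ into $K$.
\end{lemma}

\begin{proof}
Such a germ is determined by the image of a fixed unitary frame at $s$. If
there were infinitely many, a sequence $p_j$ of these images would converge to
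a frame $p$, with $p_j\neq p$. We may assume that $(p_j-p)/|p_j-p|$ has a limit
$\xi$ in a chart of the frame bundle. For frames $q$ near $p$, the normal
coordinate maps $\nu_q$ are defined on a fixed ball. By analyticity, the
pullbacks of the metric and of $J$ under $\nu_{p_j}$ are independent of $j$ on
this ball. They therefore equal the pullbacks under $\nu_p$. So each
$\nu_{p_j}\circ\nu_p^{-1}$ is a holomorphic isometry. The derivative of
$q\mapsto\nu_q\circ\nu_p^{-1}$ at $p$ in the direction $\xi$ is then a
holomorphic Killing field on an open subset of $S$. It is nonzero, since its
lift to the frame bundle takes the value $\xi$ at $p$. This contradicts
Theorem~\ref{thm:B}.
\end{proof}

\begin{proposition}\label{prop:leaves}
For almost every $x\in M$, the leaf of $B$ through $x$ is analytic and has
finite $\omega$-volume.
\end{proposition}

\begin{proof}
Identify the factor $S$ of a box with one of its plaques. Sliding along a leaf
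$L$ of $B$ gives holomorphic isometries between the germs $(S,s)$ with
$s\in L\cap S$. By Lemma~\ref{lem:discrete}, $L\cap S$ is closed and discrete
in $S$. So every leaf is a closed submanifold of $M$.

Fix a ball $S_0\Subset S$. For $s\in S_0$, let $L_s$ be the leaf through $s$
and $N(s)=\#(L_s\cap S_0)<\infty$. Let $\omega_A$ be the $A$-component of
$\omega$. For any other box $S_1\times S_1'$, the pairs in $S_0\times S_1$ that
lie on a common leaf form a countable union of graphs of local isometries,
and these preserve the measure $\omega_A^a$. Hence, for measurable $h\geq0$ on
$S_1$,
\[
\int_{S_0}\frac1{N(s)}\sum_{s_1\in L_s\cap S_1}h(s_1)\;\omega_A^a
\leq\int_{S_1}h\,\omega_A^a .
\]
Using a partition of unity subordinate to boxes, Fubini's theorem and
\eqref{eq:BT}, we get
\[
\int_{S_0}\frac1{N(s)}\Bigl(\int_{L_s}(\omega+\hth)^b\Bigr)\omega_A^a
\leq\int_M\omega_A^a\wedge(\omega+\hth)^b
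\leq\int_M(\omega+\hth)^n<\infty .
\]
So almost every $L_s$ has finite volume for $\omega+\hth$. By Bishop's theorem
its closure in $\hX$ is analytic, and so is the image of this closure in $X$.
\end{proof}

\subsection{The flat factor}

\begin{proposition}\label{prop:flat}
Assume $F\neq0$ and put $A=F^\perp$. After replacing $X$ by a quasi-\'etale
cover, all leaves of $A$ are analytic, and $X$ is a torus if $A=0$.
\end{proposition}

\begin{proof}
Let $W$ be the space of parallel fields on $\wM$, and let $e$ and $\sU$ be as in
Lemma~\ref{lem:entire}. Consider the $\Gamma$-stable group of periods
\[
\Lambda=\{\lambda\in W\mid e(y,w+\lambda)=e(y,w)
\text{ as meromorphic maps of }(y,w)\}.
\]
We claim that $\Lambda$ is a full lattice.

By Proposition~\ref{prop:leaves}, or by \eqref{eq:BT} if $A=0$, there is
$x\in\wM$ such that the leaf $L$ of $F$ through $\varpi(x)$ has finite volume.
Let $\Sigma=\{w\mid(x,w)\notin\sU\}$. Then $e_x=e(x,\cdot)$ is a local isometry
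$W\setminus\Sigma\to L$. Let $G$ be the group of complex affine isometries $g$
of $W$ with $e_x\circ g=e_x$. It is discrete, because $e_x$ is injective near
$0$. If two points of $W\setminus\Sigma$ have the same image, the resulting
germ of isometry between them is affine, and it lies in $G$ by the identity
theorem. So a fundamental domain of $G$ injects into $L$ up to a null set. By
Bieberbach's theorem, $G$ contains a full lattice $\Lambda_0$ of translations.

Choose $w$ such that $w+\Lambda_0$ avoids $\Sigma$. For $\lambda\in\Lambda_0$,
the germ
\[
h_\lambda=e(\cdot,w)^{-1}\circ e(\cdot,w+\lambda)
\]
is a holomorphic isometry of $(\wM,x)$. By \eqref{eq:flow} it fixes the
$F$-plaque through $x$ pointwise. It is therefore determined by its restriction
to the $A$-plaque, and by Lemma~\ref{lem:discrete} there are only finitely many
different $h_\lambda$. If $h_\lambda=h_\mu$, then \eqref{eq:flow} gives
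$e(y,w+\lambda+w')=e(y,w+\mu+w')$ for $(y,w')$ near $(x,0)$, so
$\lambda-\mu\in\Lambda$. Hence $\Lambda\cap\Lambda_0$ has finite index in
$\Lambda_0$. Since $\Lambda\subset G$ is discrete, the claim follows.

The group $\Gamma$ acts unitarily on $W$ and preserves a full lattice, so it
acts through a finite group. After passing to a quasi-\'etale cover, $F$ is
spanned by parallel fields on $M$. By Corollary~\ref{cor:bochner} and
Lemma~\ref{lem:H1}, the holomorphic $1$-forms on $\hX$ are then exactly the
parallel sections of $F^*$. So the leaves of $A$ are the connected components
of the fibers of the Albanese map of $\hX$, restricted to $M$. They are
therefore analytic.

If $A=0$, the parallel fields extend to $X$ by normality and integrate to an
action of $W$ on $X$. This action preserves $M$ and has open orbits there, so
$M$ is the quotient of $W$ by a discrete subgroup. As $M$ has finite volume, it
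is compact. Thus $X=M$ is a torus.
\end{proof}

\section{Splittings from analytic leaves}\label{sec:split}

\begin{proposition}\label{prop:split}
Let $T_M=A\oplus B$ be an orthogonal splitting into parallel subbundles of
ranks $a,b>0$. Assume that both leaves through almost every point are analytic.
Then there is a quasi-\'etale cover $Y'\times Z'\to X$, where $Y'$ and $Z'$ are
normal compact K\"ahler varieties of dimensions $a$ and $b$.
\end{proposition}

\begin{proof}
We close up the graph of a box.

\step{1}{The correspondence.}
There is a meromorphic map $p$ from $X$ to a compact variety whose general
fibers are closures of leaves of $B$. We recall the standard argument. The
closures of the analytic leaves form a subset of the cycle space of $\hX$. By
Fujiki's theorem, its Zariski closure has countably many irreducible
components, all compact. The cycles of one component must cover $\hX$. As leaf
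closures are Zariski dense in this component, its general cycle is reduced and
irreducible, meets $M$, and is tangent to $B$. So it is a leaf closure.
Distinct leaves are disjoint, so the incidence variety maps bimeromorphically
to $\hX$, and this defines $p$. Let $q$ be the analogous map for $A$.

Choose $x\in M$ such that the leaves $L_A$ and $L_B$ through $x$ are analytic,
with closures $Y$ and $Z$ in $X$, and such that $p$ and $q$ are holomorphic
submersions near $x$. Almost every point will do. A small box at $x$ is a
holomorphic isometry $\Phi$ from a neighborhood of $(x,x)$ in $L_A\times L_B$
to a neighborhood of $x$ in $M$. Near $(x,x,x)$, its graph is cut out in
$Y\times Z\times X\ni(y,z,w)$ by the meromorphic equations
\[
p(w)=p(y),\qquad q(w)=q(z).
\]
So the graph lies in a compact $n$-dimensional subvariety
$R\subset Y\times Z\times X$. Let $f_1,f_2,f_3:R\to X$ be the three
projections, and put $R^\circ=R\cap M^3$.

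\step{2}{The maps $f_3:R\to X$ and $(f_1,f_2):R\to Y\times Z$ are finite.}
The identity
\begin{equation}\label{eq:metrics}
f_3^*\omega=f_1^*\omega+f_2^*\omega
\end{equation}
holds on the graph of $\Phi$. By analyticity it holds on the regular locus of
$R^\circ$, which is connected. So on a dense Zariski open subset of a
resolution $\widehat R$ we have
\[
f_1^*\theta+f_2^*\theta-f_3^*\theta=dd^cv,\qquad
v=\varphi\circ f_3-\varphi\circ f_1-\varphi\circ f_2 .
\]
The left side is smooth and closed on $\widehat R$, and $v$ is bounded. Since
bounded pluriharmonic functions extend across analytic subsets, $v$ extends
smoothly to $\widehat R$.

Let $N$ be a compact connected manifold mapping holomorphically to
$\widehat R$. If $f_3$ is constant on $N$, then $v$ is psh on $N$, hence
constant. Then $f_1^*\theta$ and $f_2^*\theta$ vanish on $N$, so $f_1$ and $f_2$
are constant too. The same argument with $-v$ shows that $f_3$ is constant on
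$N$ whenever $(f_1,f_2)$ is. As $R\subset X^3$, both maps have finite fibers.

\step{3}{We may assume that $Y\setminus L_A$ and $Z\setminus L_B$ have
codimension at least two in $Y$ and $Z$.}
By Step~2, $f_3^{-1}(X^\sing)$ has dimension at most $n-2$. For $z$ outside a
proper analytic subset of $Z$, it therefore meets $f_2^{-1}(z)$ in dimension at
most $a-2$. The fiber $f_2^{-1}(z)$ is finite over $Y$. For $z$ near $x$, it
thus has an $a$-dimensional component containing the graph of $\Phi(\cdot,z)$,
and $f_3$ maps this component onto the closure of the $A$-leaf through $z$. So
for almost every point of the box, the closure of its $A$-leaf meets $X^\sing$
in codimension at least two. The same holds for $B$. We now start again from a
point $x$ that has both of these additional properties.

\step{4}{Conclusion.}
We claim that each local branch of $R$ at a point of $R^\circ$ is the graph of a
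local holomorphic isometry from $L_A\times L_B$ to $M$. At a general point of
the branch this follows from Step~2 and \eqref{eq:metrics}. In normal
coordinates, these germs of isometries extend to balls of a radius that is
uniform near the given point. Take a general point close enough to the given
one. The graph of the extended isometry shares an open set with the irreducible
branch, and so contains it. This proves the claim.

Write $R^\nu,Y^\nu,Z^\nu$ for the normalizations. By the claim, the finite maps
$R^\nu\to X$ and $R^\nu\to Y^\nu\times Z^\nu$ are \'etale on the preimage of
$R^\circ$. By Steps~2 and~3, its complement has codimension at least two. So
both maps are quasi-\'etale covers. The second one corresponds to a subgroup of
finite index in $\pi_1(L_A)\times\pi_1(L_B)$, and this contains a product of
finite index subgroups of the two factors. Let $Y'\to Y^\nu$ and $Z'\to Z^\nu$
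be the associated covers. Then $Y'\times Z'$ is a quasi-\'etale cover of
$R^\nu$, hence of $X$. The varieties $Y'$ and $Z'$ are K\"ahler, being finite
over subvarieties of $X$.
\end{proof}

\section{Proof of the decomposition theorem}\label{sec:proof}

Let $X$ be as in Theorem~\ref{thm:A}. By \cite[Corollary~1.18]{CGP23}, some
reflexive power of the canonical sheaf is trivial. The associated index-one
cover is quasi-\'etale, with trivial canonical sheaf and canonical
singularities. After a further cover we are in Setting~\ref{setting}. We argue
by induction on $n$.

Suppose first that \eqref{eq:holonomy} has at least two nonzero summands. If
$F=0$, put $A=A_1$ and $B=A_1^\perp$. Then Proposition~\ref{prop:leaves} applies
to both foliations. If $F\neq0$, put $A=F^\perp$ and $B=F$, pass to the cover of
Proposition~\ref{prop:flat}, and apply Proposition~\ref{prop:leaves} to $B$. In
either case Proposition~\ref{prop:split} yields a quasi-\'etale cover
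$Y'\times Z'\to X$ with factors of smaller dimension. The product has trivial
canonical sheaf and canonical singularities. So does each factor, as one sees
near a slice through a smooth point of the other. We conclude by induction,
since a product of quasi-\'etale covers is a quasi-\'etale cover.

If $T_M=F$, then $X$ has a quasi-\'etale cover by a torus, by
Proposition~\ref{prop:flat}.

The remaining case is $T_M=A_1$. The full holonomy group of $M$ lies in
$\SU(n)$, because $\Omega$ is parallel, and it normalizes $H_1$. The normalizer
of $\Sp(n/2)$ in $\mathrm U(n)$ is $\mathrm U(1)\cdot\Sp(n/2)$. So for either
type of $H_1$, it has finite index in the full holonomy group, and after a
quasi-\'etale cover the two groups agree. Every $H_1$-invariant element of
$\bigwedge^pT_x^*$ then extends to a parallel, hence holomorphic, form on $M$.
Conversely, by Corollary~\ref{cor:bochner}, a reflexive form on any
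quasi-\'etale cover of $X$ is parallel. It is thus the pullback of one of these
forms. The algebra of invariants is generated by the volume form if
$H_1=\SU(n)$, and by the symplectic form if $H_1=\Sp(n/2)$. Canonical
singularities are rational, so $X$ is ICY in the first case and IHS in the
second. This proves Theorem~\ref{thm:A}. \qed

\end{document}
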